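# Approximating Rank Experiments With White Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Because their distribution does not involve the margins, ranks are the usual basis for inference on a copula. Whether they retain all the information about it has been studied for parametric models, and was open for nonparametric ones. We show that they do, for all bounded decision problems at once and uniformly over infinite-dimensional classes of copulas with bounded Fisher information. This holds even if the margins are known to be analytic and almost uniform. We then identify the rank experiment, globally in Le Cam's sense, with a Gaussian white noise model whose axes are randomly warped. Locally, it is a Gaussian shift with an explicit information operator. For bivariate densities of Hölder smoothness $s$, the equivalence holds if $s>1$ and fails if $s<1$.

*Keywords:* asymptotic equivalence, copula, Le Cam distance, logarithmic Sobolev inequality, rank likelihood

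## 1. Introduction

The copula of a continuous random vector is the part of its law that survives increasing transformations of the coordinates. Ranks have the same invariance, and many procedures use nothing else. Examples are pseudo-likelihood estimators (Genest et al., 1995), rank-likelihood posteriors (Hoff, 2007), and nonparametric density estimators (Genest et al., 2009).

Invariance does not show that nothing is lost. Existing results on this question compare either local limits in parametric models (Hoff et al., 2014; Segers et al., 2014) or convergence rates for one loss function (Genest et al., 2009). To our knowledge, it was not known for any nonparametric class whether ranks are asymptotically sufficient for the copula, or which Gaussian experiment they resemble. In this paper, we answer both questions.

Take for instance an analyst who wants to estimate a copula density, test a shape constraint, and report a confidence set. She knows that the margins are very smooth, and hopes to gain by using the observed values as well as their order. Our first result says that, in the worst case over the margins, she cannot. The values may be replaced by simulated ones, arranged in the same order and generated without knowledge of the copula. Averaged over the margins, the law of the whole data set then changes by $o(1)$ in total variation.

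The argument starts by writing expectations given the ranks as weighted unconditional ones, with a product of copula densities as the weight. This weight is hard to expand when the copula is far from independence. Its entropy, however, can be bounded through a logarithmic Sobolev inequality. The bound shows that the weight depends essentially on finitely many empirical frequencies, and these are erased by a small random perturbation of the margins.

Section 2 defines the experiments and the weight. Section 3 gives examples of copula classes and of distributions for the margins. The main results are in Section 4, and Section 5 compares them with the literature. Assumptions are collected in Appendix A and proofs in Appendix B.

## 2. Ranks and random margins

### 2.1 The rank experiment

Let $d\ge2$ and let $\mathcal C$ be a class of copula densities on $(0,1)^d$. Let $f=(f_1,\dots,f_d)$ be positive continuous probability densities on $[0,1]$, with distribution functions $F_j$. We observe *iid* vectors $X_1,\dots,X_n$ with density

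$$c_f(x)=c\{F_1(x_1),\dots,F_d(x_d)\}\prod_{j=1}^d f_j(x_j),\qquad c\in\mathcal C .$$

The sample is in one-to-one correspondence with $(R,O)$. Here $R_{ij}$ is the rank of $X_{ij}$ among $X_{1j},\dots,X_{nj}$, and $O$ collects the $d$ vectors of order statistics. The law $\rho_c$ of $R$ does not depend on $f$. The *rank experiment* is $\mathcal R_n=(\rho_c:c\in\mathcal C)$.

### 2.2 Two competing experiments

To compare $\mathcal R_n$ with experiments having the same parameter, we draw the margins from a distribution $\Pi_n$ and do not reveal them. In the *sampling experiment* $\mathcal S_n$, we then observe $X_1,\dots,X_n$. In the *Gaussian experiment* $\mathcal G_n$, we observe

$$dY(x)=2\sqrt{c_f(x)}\,dx+n^{-1/2}\,dW(x),\qquad x\in[0,1]^d, \tag{1}$$

where $W$ is white noise independent of $f$. Both experiments are indexed by $c\in\mathcal C$.

### 2.3 Representation using weights

Write $\Pr_c$ and $\mathrm E_c$ for probability and expectation in $\mathcal S_n$. The index $0$ refers to the independence copula. Put $U_{ij}=F_j(X_{ij})$, and let $V$ collect the order statistics of the $U_{ij}$.

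Under $\Pr_0$, the objects $R$, $V$ and $f$ are independent, and $\Pr_c$ has density $\prod_i c(U_i)$ with respect to $\Pr_0$. As in Hoeffding (1951), the conditional law of $(V,f)$ given $R=r$ therefore has density

$$w_r(V)=\frac{\prod_{i} c(V_{r_{i1},1},\dots,V_{r_{id},d})}{\mathrm E_0\prod_{i} c(V_{r_{i1},1},\dots,V_{r_{id},d})}$$

with respect to the law of $(V,f)$ under $\Pr_0$.

Let $\Omega_n$ be the law of $O$ under $\Pr_0$, and $\mathcal L_c(R,O)$ the law of $(R,O)$ under $\Pr_c$. With $\|P-Q\|=\sup_A|P(A)-Q(A)|$, we get

$$2\,\|\mathcal L_c(R,O)-\rho_c\otimes\Omega_n\|=\sum_r\rho_c(r)\,\mathrm E_0\bigl|\mathrm E_0(w_r\mid O)-1\bigr| . \tag{2}$$

The measure $\rho_c\otimes\Omega_n$ can be simulated from the ranks alone. One draws $f$ from $\Pi_n$, draws an independent sample from each $f_j$, and reorders these samples according to $R$.

## 3. Examples

### 3.1 Examples of copula classes

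Our condition on $\mathcal C$ is that the truncated Fisher information

$$J_a(c)=\sum_{j=1}^d\int\min(u_j,1-u_j,a)\,\frac{\{\partial_jc(u)\}^2}{c(u)}\,du$$

tends to zero as $a\to0$, uniformly over the class.

**Example 1** (Bounded Fisher information). Since $J_a(c)\le a\int|\nabla c|^2/c$, the condition holds whenever the last integral is bounded over $\mathcal C$. The densities need not be uniformly bounded away from zero or infinity.

**Example 2** (Hölder balls). Let $s>0$ and let $k$ be the largest integer strictly below $s$. Denote by $\mathcal H_d(s,M)$ the set of functions $g\ge1/M$ on $[0,1]^d$ with the following two properties:

- the derivatives of order $0,\dots,k$ are bounded by $M$;
- those of order $k$ are $(s-k)$-Hölder with constant $M$.

Let $\mathcal C(s,M)$ be the set of copula densities in $\mathcal H_d(s,M)$. For $s\ge1$, this is a special case of Example 1.

### 3.2 Distributions for the margins

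The distribution $\Pi_n$ only has to be spread out on the scale $n^{-1/2}$.

**Example 3** (Cosine series). Let $\xi_{jk}$ be independent and uniform on $[-1,1]$, and set

$$f_j(t)=1+\tau_n\sum_{k\ge1}2^{-k-1}\xi_{jk}\cos(\pi kt),\qquad 0<\tau_n\le1,\quad \sqrt n\,\tau_n\to\infty. \tag{3}$$

These margins are analytic and lie within $\tau_n/2$ of the uniform density. The choice $\tau_n=1$ gives a distribution that does not change with $n$.

## 4. Asymptotic theory

### 4.1 Setup and notation

For experiments $\mathcal E=(P_c)$ and $\mathcal E'=(P'_c)$, the deficiency is $\delta(\mathcal E,\mathcal E')=\inf_K\sup_c\|KP_c-P'_c\|$, where the infimum runs over Markov kernels. The Le Cam distance $\Delta$ is the larger of the two deficiencies. Two sequences of experiments are *asymptotically equivalent* if $\Delta\to0$.

Let $\mathbb H$ be the Hilbert space of $d$-tuples $b=(b_1,\dots,b_d)$ of mean-zero functions in $L^2[0,1]$, and put $B_j(t)=\int_0^tb_j$. For $c_0\in\mathcal C(s,M)$ with $s>1$, define

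$$Tb=c_0^{-1/2}\sum_{j=1}^d\partial_j\{B_j(u_j)\,c_0(u)\},\qquad b\in\mathbb H .$$

The range $\mathcal T\subset L^2([0,1]^d)$ of $T$ is the tangent space generated by changes of the margins. We write $P^\perp$ for the projection onto its orthogonal complement $\mathcal T^\perp$.

### 4.2 Main results

The first theorem says that the order statistics are asymptotically ancillary and independent of the ranks.

**Theorem 1** (Asymptotic sufficiency). *Under (A1)–(A2),*

$$\varepsilon_n:=\sup_{c\in\mathcal C}\|\mathcal L_c(R,O)-\rho_c\otimes\Omega_n\|\to0 .$$

*In particular, $\Delta(\mathcal R_n,\mathcal S_n)\to0$.*

The result is global: $c$ is not restricted to a neighborhood of any copula. With more smoothness, the ranks can also be converted into a Gaussian observation and back.

**Theorem 2** (Equivalence with white noise). *Under (A2)–(A3), $\Delta(\mathcal R_n,\mathcal G_n)\to0$. For $d=2$, this covers $\mathcal C(s,M)$ for every $s>1$.*

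Near a given copula, the random margins can be eliminated.

**Theorem 3** (Local Gaussian shift). *Let $s>d^2/4$, $c_0\in\mathcal C(s,M)$ and $\beta_n=o(n^{-1/4})$. Put $\mu_c=\sqrt n\,(c-c_0)/\sqrt{c_0}$. On the parameter set $\{c\in\mathcal C(s,M):\|c-c_0\|_\infty\le\beta_n\}$, the rank experiment is asymptotically equivalent to observing*

$$\langle\mu_c,h\rangle+W(h),\qquad h\in\mathcal T^\perp . \tag{4}$$

*Moreover, $\mu_c-P^\perp\mu_c=A\mu_c$ for a Hilbert–Schmidt operator $A$ that depends only on $c_0$.*

These neighborhoods are of nonparametric size, since the sup-norm estimation rate $(\log n/n)^{s/(2s+d)}$ is $o(n^{-1/4})$. With known margins, one would observe (4) for all $h\in L^2$. The information lost by not knowing them is thus the trace-class quadratic form $\|A\mu_c\|^2$.

Our last theorem shows that one derivative is needed.

**Theorem 4** (Sharpness). *Let $0<s<1$, $M>1$ and $\mathcal C=\mathcal C(s,M)$. Let $\Pi_n$ be given by (3) with $\tau_n=\lfloor\log n\rfloor/\sqrt n$. Then*

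$$\liminf_n\delta(\mathcal R_n,\mathcal S_n)\ge\tfrac12,\qquad \liminf_n\delta(\mathcal R_n,\mathcal G_n)\ge\tfrac12 .$$

### 4.3 Examples continued

We return to the analyst of Section 1. Let $\mathcal F_n$ be any set of margins with $\Pi_n(\mathcal F_n)=1$. By Example 3, it may consist of analytic densities within $\log n/\sqrt n$ of the uniform one.

**Corollary 1** (Decision rules). *Assume (A1)–(A2). For every decision rule based on the sample, there is a randomized rule based on the ranks with the following property. For every $[0,1]$-valued loss depending on $c$ and the decision, and every $c\in\mathcal C$, its risk is at most $\varepsilon_n$ plus the supremum over $f\in\mathcal F_n$ of the original risk at $(c,f)$.*

Theorem 1 also justifies the rank likelihood for nonparametric Bayesian inference.

**Corollary 2** (Posteriors). *Assume (A1)–(A2), and give $c$ any prior on $\mathcal C$, independently of $f\sim\Pi_n$. The total variation distance between the posterior of $c$ given the sample and that given the ranks has expectation at most $2\varepsilon_n$ under the joint law.*

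Near independence, even exact knowledge of the margins does not help.

**Corollary 3** (Adaptivity). *In Theorem 3, let $c_0\equiv1$. Then the rank experiment is asymptotically equivalent to observing an iid sample from $c$ itself.*

## 5. Discussion

Asymptotic sufficiency of ranks under contiguous alternatives is classical (Hájek and Šidák, 1967), and Hallin and Werker (2003) connect it with semiparametric efficiency. Bickel and Ritov (1997) prove local asymptotic normality of ranks in transformation models. Closest to our work, Hoff et al. (2014) obtain the local limit of the rank likelihood in parametric Gaussian copula models. Segers et al. (2014) construct efficient rank-based estimators for those models. The efficient sieve estimators of Chen et al. (2006) cover other parametric copulas but use more than the ranks. In the nonparametric setting, Genest et al. (2009) show that rank-based wavelet estimators retain the rates available with known margins.

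Our results go beyond these in several ways:

- The copula ranges over an infinite-dimensional class, and Theorems 1 and 2 involve no localization.
- The comparison is in total variation. It covers all bounded losses, including exact constants, tests and confidence sets.
- The approximating Gaussian experiment is identified, and the smoothness threshold is determined for $d=2$ up to its endpoint.

The Gaussian step rests on the univariate theory of Nussbaum (1996) and Brown et al. (2004). Lemma 1 is related to the broken sample problem (Bai and Hsing, 2005; Jiao et al., 2025), where second moments are used to bound the information in the order statistics. Here we need a bound conditional on the ranks, and one that improves on fine scales.

Three limitations remain. First, Theorem 2 is not decided at $s=1$ for $d=2$, and we do not claim that the exponent $d^2/4$ is optimal for $d\ge3$. Second, Theorem 4 concerns one admissible $\Pi_n$, not all of them. Third, (A1) restricts the boundary behavior of $c$. It fails for Gaussian copulas with nonzero correlation, so our results do not contain those of Hoff et al. (2014).

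## A. Assumptions

**(A1)** Every $c\in\mathcal C$ is positive and locally Lipschitz on $(0,1)^d$, and $\sup_{c\in\mathcal C}J_a(c)\to0$ as $a\to0$.

**(A2)** The distributions $\Pi_n$ satisfy the following.

1. They are concentrated on one compact set $\mathcal K\subset C[0,1]^d$ of $d$-tuples of strictly positive probability densities.
2. There is a dense linear subspace $\mathcal B\subset\mathbb H$ of continuous tuples such that, for every $b\in\mathcal B$ and $f\sim\Pi_n$, the total variation distance between the laws of $f+n^{-1/2}b$ and $f$ tends to zero.

**(A3)** For some $s>d^2/4$ and $M<\infty$, we have $\mathcal C\subset\mathcal C(s,M)$, and all margins in $\mathcal K$ belong to $\mathcal H_1(s,M)$.

Assumption (A3) implies (A1). Since $J_1\le J_a/a$ for $a\le1$, (A1) implies that $J_1$ is bounded on $\mathcal C$.

Example 3 satisfies (A2) with $\mathcal B$ the tuples of mean-zero cosine polynomials. Indeed, such a shift moves finitely many $\xi_{jk}$, each by $O(n^{-1/2}\tau_n^{-1})$. The example also satisfies the condition on the margins in (A3) for every $s$, if $M$ is large enough.

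## B. Proofs

### B.1 The entropy of the weight

**Lemma 1.** *Assume (A1). Partition $[0,1]$ into finitely many intervals $I$ of length at most $a$. Let $N$ be the array of counts $N_{jI}=\#\{i:U_{ij}\in I\}$. Then, for $c\in\mathcal C$,*

$$\sum_r\rho_c(r)\,\mathrm E_0\Bigl[w_r\log\frac{w_r}{\mathrm E_0(w_r\mid N)}\Bigr]\le J_a(c).$$

*Proof.* Write $\operatorname{Ent}(w)=\mathrm E(w\log w)-\mathrm Ew\log\mathrm Ew$. For the uniform distribution on the unit sphere $S^p$, Mueller and Weissler (1982) show that

$$\operatorname{Ent}(g^2)\le\frac2p\,\mathrm E|\nabla g|^2,\qquad g\in W^{1,2}(S^p).$$

We first transfer this inequality to order statistics; compare Stannat (2000). Let $z$ be uniform on $S^{2m+1}\subset\mathbb C^{m+1}$. Then $v_i=|z_0|^2+\dots+|z_{i-1}|^2$, $1\le i\le m$, are the order statistics of $m$ uniform variables. Their spherical gradients satisfy $\nabla v_i\cdot\nabla v_k=4(v_i\wedge v_k-v_iv_k)$.

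Take $g=\sqrt w$ and rescale to $I=[t,t']$. For a positive, integrable, locally Lipschitz function $w$ of $m$ ordered uniform points in $I$, we obtain

$$\operatorname{Ent}(w)\le\frac2{2m+1}\,\mathrm E\Bigl[w\sum_{i,k}\Gamma_I(v_i,v_k)\,\partial_i\log w\,\partial_k\log w\Bigr], \tag{5}$$

where $\Gamma_I(u,v)=(u\wedge v-t)(t'-u\vee v)$. No boundary condition is needed. The boundary of the simplex lifts to a set of codimension two in the sphere, so $g\in W^{1,2}$ whenever the right side is finite.

Under $\Pr_0$ and given $N$, the points in the different cells $(j,I)$ are independent vectors of uniform order statistics. Entropy is subadditive over product measures, so we may apply (5) to $w_r$ in each cell and sum. Put $\sigma_j=\partial_j\log c$. The derivative of $\log w_r$ with respect to $V_{r_{ij},j}$ is $\sigma_j(U_i)$. Averaging over $N$ and $r$ turns the weighted expectation back into $\mathrm E_c$. The left side of the lemma is thus at most

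$$\sum_{j,I}\mathrm E_c\Bigl[\frac2{2N_{jI}+1}\sum_{i,k:\,U_{ij},U_{kj}\in I}\Gamma_I(U_{ij},U_{kj})\,\sigma_j(U_i)\,\sigma_j(U_k)\Bigr]. \tag{6}$$

Under $\Pr_c$, the vectors $U_i$ are *iid*. By Cauchy–Schwarz and $J_1(c)<\infty$, the function $\partial_jc$ is integrable on slabs where $u_j$ stays away from $0$ and $1$. Since the $j$th margin of $c$ is constant, Fubini's theorem gives

$$\mathrm E_c\{\sigma_j(U_i)\mid U_{ij}=u\}=\int\partial_jc\;du_{-j}=0\quad\text{for almost every }u .$$

Hence the terms with $i\ne k$ in (6) vanish on conditioning on $U_{1j},\dots,U_{nj}$.

Put $\iota_j(u)=\int(\partial_jc)^2/c\;du_{-j}$. Given $N_{jI}$, the points in $I$ are uniform. The contribution of the cell $(j,I)$ to (6) is therefore at most $|I|^{-1}\int_I\Gamma_I(u,u)\,\iota_j(u)\,du$. Finally, $\Gamma_I(u,u)/|I|\le\min(u,1-u,a)$. ∎

### B.2 Finite-dimensional approximation of the weight

For an integer $K\ge2$, let $S_{jk}=\#\{i:U_{ij}\le k/K\}$. Define $Z\in\mathbb R^{d(K-1)}$ by

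$$Z_{jk}=n^{-1/2}(S_{jk}-nk/K),\qquad 1\le j\le d,\quad 1\le k<K .$$

Let $\Phi_{K,L}$ be the class of functions $\mathbb R^{d(K-1)}\to[0,L]$ that are $L$-Lipschitz for the $\ell^1$ norm.

**Lemma 2.** *Assume (A1) and let $\eta>0$. There are $K$ and $L$ such that, for all large $n$ and all $c\in\mathcal C$, one can find $\varphi_r\in\Phi_{K,L}$ with*

$$\sum_r\rho_c(r)\,\mathrm E_0|w_r-\varphi_r(Z)|\le\eta .$$

*Proof.* For a family $h=(h_r)$, write $\|h\|_*=\sum_r\rho_c(r)\mathrm E_0|h_r|$. Let $\mathsf E$ be conditional expectation under $\Pr_0$ given $S=(S_{jk})$. Let $\mathsf E'$ be conditional expectation given the midpoint counts

$$S'_{jk}=\#\{i:U_{ij}\le(k-\tfrac12)/K\},\qquad 1\le k\le K .$$

Lemma 1, Pinsker's inequality and Jensen's inequality bound both $\|w-\mathsf Ew\|_*$ and $\|w-\mathsf E'w\|_*$ by $\{2J_{1/K}(c)\}^{1/2}$. Lemma 1 with the trivial partition gives $\|w-w\wedge\Lambda\|_*\le\{J_1(c)+1\}/\log\Lambda$ for $\Lambda>1$. Conditional expectations are contractions, so

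$$\|w-\mathsf E\mathsf E'(w\wedge\Lambda)\|_*\le2\{2J_{1/K}(c)\}^{1/2}+\frac{J_1(c)+1}{\log\Lambda}.$$

Fix $K$ and $\Lambda$ so that this is at most $\eta/2$ for all $c\in\mathcal C$.

The function $\mathsf E\mathsf E'(w_r\wedge\Lambda)$ is the average of a $[0,\Lambda]$-valued function of $S'$ under the conditional law of $S'$ given $S$. Under this law the $S'_{jk}$ are independent, and

$$S'_{jk}\sim S_{j,k-1}+\mathrm{Bin}(S_{jk}-S_{j,k-1},\tfrac12).$$

Shifting $\mathrm{Bin}(m,\frac12)$ by one, or raising $m$ by one, changes it by at most $m^{-1/2}$ in total variation.

Consider the event that all cell counts $S_{jk}-S_{j,k-1}$ are at least $n/(2K)$. On it, $\mathsf E\mathsf E'(w_r\wedge\Lambda)$ is therefore a Lipschitz function of $Z$ with constant $L=3\Lambda\sqrt{2K}$. Extend this function to some $\varphi_r\in\Phi_{K,L}$. The complementary event has $\Pr_0$-probability tending to zero, which completes the proof. ∎

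### B.3 Random margins erase the frequencies

**Lemma 3.** *Under (A2), for fixed $K$ and $L$,*

$$\sup_{\varphi\in\Phi_{K,L}}\mathrm E_0\bigl|\mathrm E_0\{\varphi(Z)\mid O\}-\mathrm E_0\varphi(Z)\bigr|\to0 .$$

*Proof.* The vectors $Z$ are tight, and $\Phi_{K,L}$ is totally bounded in the sup-norm on every ball. It is thus enough to treat one $\varphi$.

Let $\mathbb W$ be an isonormal Gaussian process on $\mathbb H$. Let $Z_\infty$ be the vector of its values at the centered indicators that define $Z$, and put $\bar\varphi=\mathrm E\varphi(Z_\infty)=\lim\mathrm E_0\varphi(Z)$. We must show that

$$\mathrm E_0[g_n(O)\{\varphi(Z)-\bar\varphi\}]\to0\quad\text{for every sequence of measurable }g_n\text{ with }|g_n|\le1 .$$

*Step 1: weights that are uncorrelated with the data.* For $b\in\mathcal B$ and $f\in\mathcal K$, define $h^{f,b}\in\mathbb H$ by $h^{f,b}_j=(b_j/f_j)\circ F_j^{-1}$. Set

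$$\lambda_n(b)=\prod_{i,j}\bigl\{1+n^{-1/2}h_j^{f,b}(U_{ij})\bigr\}.$$

For large $n$, this is the likelihood ratio of the margins $f+n^{-1/2}b$ to $f$ under the independence copula. Let $G_n(f)$ be the expectation of $g_n(O)$ under this copula and margins $f$. For every bounded Lipschitz function $\alpha$ on $C[0,1]^d$,

$$\mathrm E_0[\alpha(f)\,g_n(O)\{\lambda_n(b)-1\}]=\int\alpha(f)\{G_n(f+n^{-1/2}b)-G_n(f)\}\,\Pi_n(df)\to0 . \tag{7}$$

To see this, replace $\alpha(f)$ by $\alpha(f+n^{-1/2}b)$ in the first term and use (A2).

*Step 2: approximation by such weights.* Put $\mathcal E(h)=\exp\{\mathbb W(h)-\|h\|^2/2\}$. The map $h\mapsto\mathcal E(h)$ is continuous into $L^2$. Its values span a dense subspace of the square-integrable functions of $\mathbb W$ (Janson, 1997, Chapter 3).

For fixed $f$, the formula for $h^{f,b}$ defines a linear homeomorphism of $\mathbb H$, so $\{h^{f,b}:b\in\mathcal B\}$ is dense. Given $\eta>0$, the centered variable $\varphi(Z_\infty)-\bar\varphi$ is therefore within less than $\eta$ in $L^1$ of a finite linear combination of variables $\mathcal E(h^{f,b})-1$ with $b\in\mathcal B$.

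For fixed $b\in\mathcal B$, the map $f\mapsto h^{f,b}$ is continuous in the sup-norm. The same combination thus works in a neighborhood of $f$. A Lipschitz partition of unity on the compact set $\mathcal K$ now gives $b^1,\dots,b^p\in\mathcal B$ and bounded Lipschitz functions $\alpha_1,\dots,\alpha_p$ such that

$$\sup_{f\in\mathcal K}\mathrm E\Bigl|\varphi(Z_\infty)-\bar\varphi-\sum_l\alpha_l(f)\{\mathcal E(h^{f,b^l})-1\}\Bigr|\le\eta .$$

*Step 3: passage to finite $n$.* Condition on margins $f^{(n)}\to f$ in $\mathcal K$. The central limit theorem and a Taylor expansion of the logarithm give

$$\bigl(Z,\lambda_n(b^1),\dots,\lambda_n(b^p)\bigr)\rightsquigarrow\bigl(Z_\infty,\mathcal E(h^{f,b^1}),\dots,\mathcal E(h^{f,b^p})\bigr).$$

The second moment of $\lambda_n(b)$ is at most $\exp\|h^{f^{(n)},b}\|^2$, which gives uniform integrability. By compactness of $\mathcal K$,

$$\limsup_n\mathrm E_0\Bigl|\varphi(Z)-\bar\varphi-\sum_l\alpha_l(f)\{\lambda_n(b^l)-1\}\Bigr|\le\eta .$$

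Together with (7), this proves the claim, since $\eta$ was arbitrary. ∎

### B.4 Proofs of Theorem 1 and Corollaries 1 and 2

Take $\varphi_r$ from Lemma 2. Since $\mathrm E_0w_r=1$,

$$\mathrm E_0|\mathrm E_0(w_r\mid O)-1|\le2\,\mathrm E_0|w_r-\varphi_r(Z)|+\mathrm E_0\bigl|\mathrm E_0\{\varphi_r(Z)\mid O\}-\mathrm E_0\varphi_r(Z)\bigr|.$$

By (2) and Lemma 3, $\limsup\varepsilon_n\le\eta$ for every $\eta>0$. The ranks are a function of the sample, and the simulation in Section 2.3 is a kernel in the other direction. This proves Theorem 1.

For Corollary 1, apply the given rule to the simulated sample. Its risk is then within $\varepsilon_n$ of the $\Pi_n$-average of the original risk.

For Corollary 2, compare the joint law of $(c,R,O)$ with the one in which $O\sim\Omega_n$ is independent of $(c,R)$. The two are within $\varepsilon_n$, and under the second the posterior given $(R,O)$ is the rank posterior. If two joint laws are within $\varepsilon_n$, their conditional laws are within $2\varepsilon_n$ on average. ∎

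### B.5 Proof of Theorem 2

We use the following bound of Brown et al. (2004, Theorem 3 and the invertible mappings of their Section 2). Let $q\ge q_0>0$ be a probability density on $[0,1]$ with Haar coefficients $\theta_{kl}$, $0\le l<2^k$. Consider a Poisson process with intensity $nq$, and white noise with drift $2\sqrt q$ and noise level $n^{-1/2}$. For every $k_0\ge0$, there are kernels in both directions that depend only on $n$ and $k_0$. Their squared total variation errors are at most

$$C(q_0)\Bigl\{\frac{4^{k_0}}n+\sum_{k\ge k_0}2^k\sum_l\theta_{kl}^2+\frac n{4^{k_0}}\sum_{k\ge k_0}2^{3k}\sum_l\theta_{kl}^4\Bigr\}. \tag{8}$$

**Lemma 4.** *Let $d\ge2$ and $s>d^2/4$, and let $\mathcal D$ be the set of probability densities in $\mathcal H_d(s,M)$. Observing $n$ iid draws from $p\in\mathcal D$ is asymptotically equivalent to observing $dY=2\sqrt p\,dx+n^{-1/2}dW$.*

*Proof.* Constants $C$ depend only on $d$, $s$ and $M$. The inequality $s>d^2/4$ is equivalent to $(s-1)/(2s+d)>(d-2)/(2d)$, and it implies $s>d/2$. We can thus fix $\gamma<1/(2s+d)$ with

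$$(s-1)\gamma>\frac{d-2}{2d},\qquad 2s\gamma>\frac12 .$$

*Step 1: pilot estimators.* Consider a sample, a Poisson process, or white noise, each of size proportional to $n$. Estimate $p$ (or $\sqrt p$ in white noise) by projection on piecewise polynomials of degree below $s$, with mesh of order $n^{-1/(2s+d)}$. The usual bias bound, an exponential inequality and a union bound give a sup-norm error of order $n^{-s/(2s+d)}\sqrt{\log n}$.

Replace the estimator by the nearest element $\hat p$ of a finite $n^{-1}$-net of $\mathcal D$. With probability tending to one uniformly in $p$, we have $\|\hat p-p\|_\infty\le n^{-s\gamma}$. On this event, the interpolation inequality for Hölder norms shows that $p/\hat p$ has Lipschitz constant at most $\lambda:=Cn^{-(s-1)\gamma}$.

*Step 2: Poissonization.* We add simulated observations, in the spirit of Le Cam (1974). Appending $O(\sqrt n\log n)$ draws from $\hat p$ instead of $p$ costs

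$$o(1)+O\bigl\{(\sqrt n\log n\cdot n^{-2s\gamma})^{1/2}\bigr\}=o(1)$$

in total variation. A Poisson variable with mean $n$ is within $\sqrt n\log n$ of $n$ with probability tending to one. By adding and discarding points, we can therefore pass between the sample and a Poisson process with intensity $np$, in both directions.

*Step 3: local equivalence.* Fix $p_0\in\mathcal D$, and consider those $p\in\mathcal D$ for which $p/p_0$ has Lipschitz constant at most $\lambda$. The triangular Knothe–Rosenblatt map from the uniform law to $p_0$ is $C$-Lipschitz, because $p_0$ is Lipschitz and bounded below. Compose it with the map $[0,1]\to[0,1]^d$ that deals binary digits cyclically to the coordinates.

The result is a measure isomorphism $\vartheta$ from Lebesgue measure on $[0,1]$ to $p_0(x)\,dx$. It sends dyadic intervals of length $2^{-k}$ to sets of diameter at most $C2^{-k/d}$. Put $q=(p/p_0)\circ\vartheta$, a probability density with $q\ge M^{-2}$.

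The map $\vartheta^{-1}$ turns the Poisson process into one with intensity $nq$. Likewise, $D\mapsto\int_{\vartheta(D)}\sqrt{p_0}\,dY$ is white noise with drift $2\sqrt q$. Both transformations are invertible.

Choose $k_1$ with $2^{k_1}\asymp(n\lambda^2\log n)^{d/2}$, and replace $q$ by its averages over dyadic intervals of length $2^{-k_1}$. In both experiments, the squared Hellinger error is at most $Cn\lambda^22^{-2k_1/d}\to0$. The Haar coefficients now vanish for $k\ge k_1$ and otherwise satisfy $|\theta_{kl}|\le C\lambda2^{-k/2-k/d}$. Put

$$\zeta=\lambda^2\sum_{k<k_1}2^{k(1-2/d)}\le C\lambda^dn^{(d-2)/2}(\log n)^{d/2}\to0 .$$

The two sums in (8) are at most $C\zeta$ and $C\zeta^2$. Since $n\zeta\ge n\lambda^2\to\infty$, we may choose $4^{k_0}\asymp n\zeta$. Then (8) is at most $C\zeta$, uniformly in $p_0$ and $p$.

*Step 4: globalization.* We use the two-step device of Nussbaum (1996). Both the Poisson and the Gaussian experiment are equivalent to two independent experiments of their own type, of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. Compute $\hat p$ from the first half, and convert the second by the kernel of Step 3 with $p_0=\hat p$. Then compute a new pilot from the converted half, and convert the first. Each conversion has error $o(1)$ uniformly in $p$. The scheme works in either direction. ∎

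Under (A3), all densities $c_f$ with $c\in\mathcal C$ and $f\in\mathcal K$ lie in $\mathcal H_d(s,M')$ for some $M'$. The kernels of Lemma 4 do not depend on $(c,f)$. Integrating over $\Pi_n$ thus gives $\Delta(\mathcal S_n,\mathcal G_n)\to0$. Together with Theorem 1, this proves Theorem 2. ∎

### B.6 Proofs of Theorem 3 and Corollary 3

*Step 1: the operator $A$.* Write $T=T_0+T_1$, where

$$T_0b=\sqrt{c_0}\sum_jb_j(u_j),\qquad T_1b=c_0^{-1/2}\sum_jB_j(u_j)\,\partial_jc_0 .$$

Both operators are bounded. The operator $T_1$ is Hilbert–Schmidt, because $b_j\mapsto B_j$ is. The adjoint $T_0^*$ maps $h$ to the centered margins of $h\sqrt{c_0}$.

Since $B_j(0)=B_j(1)=0$ and $c_0$ has uniform margins, $T_0^*T$ is the identity. In particular, $\mathcal T$ is closed. Since $c$ and $c_0$ have the same margins, $T_0^*\mu_c=0$.

Write $\mu_c-P^\perp\mu_c=Tb'$. Applying $T_0^*$ gives $b'=-T_0^*P^\perp\mu_c$. From $P^\perp T=0$ we get $T_0^*P^\perp=-T_1^*P^\perp$. Hence

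$$\mu_c-P^\perp\mu_c=A\mu_c,\qquad A=TT_1^*P^\perp ,$$

and $A$ is Hilbert–Schmidt with range in $\mathcal T$.

*Step 2: linearization.* Apply Theorem 2 with (3) and $\tau_n=\lfloor\log n\rfloor/\sqrt n$. Put $b=\sqrt n\,(f-1)$, so that $\|b_j\|_\infty\le\log n$. By interpolation, $\|\nabla(c-c_0)\|_\infty$ is polynomially small in $n$. As $\nabla c$ is Hölder continuous, Taylor's formula gives

$$c_f=c+n^{-1/2}\sqrt{c_0}\,Tb+o(n^{-1/2}).$$

Using $\beta_n^2=o(n^{-1/2})$, we obtain

$$2\sqrt n\,(\sqrt{c_f}-\sqrt{c_0})=\mu_c+Tb+o(1),$$

uniformly in $c$, $f$ and the argument. The rank experiment is thus asymptotically equivalent to observing $\tilde Y=\mu_c+Tb+W$ with $b$ random.

*Step 3: removal of the tangent space.* Split $\tilde Y$ and $W$ into their restrictions to $\mathcal T^\perp$ and $\mathcal T$. The restriction $\tilde Y^\perp$ is (4). It remains to simulate $\tilde Y^{\mathcal T}$ from it.

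Since $A$ is Hilbert–Schmidt, $AW^\perp$ is a well-defined random element of $\mathcal T$, and $A\tilde Y^\perp=A\mu_c+AW^\perp$. Let $\nu_n$ be the law of $Tb+W^{\mathcal T}$, which is independent of $W^\perp$. Given $\tilde Y^\perp$, the law of $\tilde Y^{\mathcal T}$ is $\nu_n$ shifted by $A\mu_c$. We simulate from $\nu_n$ shifted by $A\tilde Y^\perp$ instead.

The error is $\mathrm E\,\omega_n(AW^\perp)$, where $\omega_n(t)$ is the total variation distance between $\nu_n$ and its shift by $t\in\mathcal T$. This error does not depend on $c$. By (A2), $\omega_n(t)\to0$ for $t$ in the dense set $T\mathcal B$. The Gaussian component of $\nu_n$ gives $\omega_n(t)\le\omega_n(t')+\|t-t'\|$. Hence $\omega_n\to0$ pointwise on $\mathcal T$, and dominated convergence proves Theorem 3.

For Corollary 3, use Lemma 4 and Step 2 with $b=0$. They show that a sample from $c$ is asymptotically equivalent to $\mu_c+W$ on all of $L^2$. If $c_0\equiv1$, then $T_1=0$ and so $\mu_c\in\mathcal T^\perp$. The restriction (4) is therefore sufficient. ∎

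### B.7 Proof of Theorem 4

Put $m=\lfloor\log n\rfloor$, $\ell=\lceil m^{4/(1-s)}\rceil$ and $\alpha=m^{-2}n^{-1/2}$. Let $\psi(t)=t+\alpha\sin(2\pi mt)$, and define

$$c^0(u)=1+\kappa\ell^{-s}\sin(2\pi\ell u_1)\cos(\pi u_2),\qquad c^1(u)=c^0\{\psi(u_1),u_2,\dots,u_d\}.$$

Since $\psi(1-t)=1-\psi(t)$, both are copula densities. For a small fixed $\kappa>0$ and large $n$, they lie in $\mathcal C(s,M)$.

*The ranks cannot separate them.* The density $c^1(u)\psi'(u_1)$ has copula $c^0$. Its squared Hellinger distance from $c^1$ is at most $\int(\psi'-1)^2=2\pi^2/(nm^2)$. Hence $\|\rho_{c^0}-\rho_{c^1}\|\to0$.

*The other two experiments can.* Put $G=2\pi\kappa\ell^{1-s}\asymp m^4$. For $e\in\{0,1\}$, and uniformly over the margins (3), Taylor's formula gives

$$c^e_f(x)-c^0(x)=G\cos(2\pi\ell x_1)\cos(\pi x_2)\bigl\{F_1(x_1)-x_1+e\alpha\sin(2\pi mx_1)\bigr\}+O(mn^{-1/2}).$$

Let $\chi(x)=\cos(2\pi\ell x_1)\cos(\pi x_2)\sin(2\pi mx_1)$. The function $\cos^2(2\pi\ell t)\sin(2\pi mt)$ is a combination of $\sin(\pi kt)$ with $k\in\{2m,\,4\ell-2m,\,4\ell+2m\}$. The coefficient for $k=2m$ is $1/2$. By (3), the sine coefficients of $F_1(t)-t$ at these three frequencies are $O(m4^{-m}n^{-1/2})$. Therefore

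$$\int\chi\,(c^e_f-c^0)=e\,G\alpha/8+O(mn^{-1/2}),\qquad G\alpha\asymp m^2n^{-1/2}. \tag{9}$$

In $\mathcal S_n$ and given $f$, the statistic $n^{-1}\sum_i\chi(X_i)-\int\chi c^0$ has mean (9) and variance at most $1/n$. In $\mathcal G_n$, use $\int\chi\sqrt{c^0}\,(dY-2\sqrt{c^0}\,dx)$. Its variance is $O(1/n)$, and its mean differs from (9) by $O(\|c^e_f-c^0\|_\infty^2)=o(n^{-1/2})$.

In both experiments, the test with threshold $G\alpha/16$ has error probabilities tending to zero. The laws under $c^0$ and $c^1$ are thus at total variation distance $1-o(1)$. Kernels do not increase this distance, so the triangle inequality shows that both deficiencies are at least $1/2-o(1)$. ∎
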